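\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sgn}{\operatorname{sign}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Pseudorandom generation with a polylogarithmic seed for non-oblivious read-twice branching programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Read-twice branching programs model computations which have little memory but may look at each random bit a second time. We construct an explicit pseudorandom generator for all such programs, including those which choose their next query from the bits already seen. For $n$ variables, size $S$ and error $\varepsilon$, the seed length is $O(\log^2(nS/\varepsilon)\log^9 n)$. The analysis is an induction on the number of variables in which a Cauchy--Schwarz step is repeated logarithmically many times with no loss of accuracy. The generator is applied to the comparison of read-once programs and to machines with two heads on a random tape.
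\end{abstract}

\noindent\textbf{Keywords}: Adaptive queries; Bounded independence; Derandomization; Hypercontractivity; Read-twice branching programs.

\section{Introduction}

Reducing the randomness used by computations with small memory is a long-standing problem in complexity theory. The usual tool is a pseudorandom generator. A map $G:\{0,1\}^s\to\{-1,1\}^n$ is said to fool a class of Boolean functions with error $\varepsilon$ if every $f$ in the class satisfies
\begin{equation}
\bigl|\E f(G(\omega))-\E f(x)\bigr|\le\varepsilon,
\label{prg}
\end{equation}
where the seed $\omega$ and the input $x$ are uniformly distributed. We call $s$ the seed length. Small memory corresponds to functions computed by branching programs of polynomial size, and the difficulty of achieving \eqref{prg} depends on how often, and in what order, a program may read its input.

For programs which read each bit once in a known order, \cite{Nisan} and \cite{INW} obtained seed length $O(\log^2n)$. The second of these generators also allows a single head to move back and forth along the input, provided that it visits each cell a bounded number of times \citep[see also][]{CHW}. \cite{FK} obtained seed length $O(\log^3n)$ for read-once programs in an unknown order, using the bounded independence plus noise approach of \cite{HLV}, which goes back to \cite{AW}. \cite{CLTW} extended this bound to read-once programs whose order depends on the input.

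Much less is known once a bit can be read twice, although exponential lower bounds for such programs have been available for over thirty years \citep{BRS,Okol}. A program is oblivious if its sequence of queries is fixed in advance. \cite{GV} gave seed length $\widetilde O(\sqrt n)$ for oblivious read-twice programs when this sequence is known to the generator, and \cite{CHW} report a later improvement of these bounds by Doron and Lang. \cite{BPW} allowed an unknown sequence, with seed length $(1-\Omega(1))n$. For non-oblivious programs over bits, the generator of \cite{IMZ} has seed length $S^{1/2+o(1)}$ for size $S$, which gives no saving when $S\ge n^2$.

This paper shows that a polylogarithmic seed suffices for general read-twice programs of polynomial size. The programs need not be oblivious or layered, and the generator knows nothing about them except a bound on their size. As far as we know, this is the first such generator. The construction is the polarizing walk of \cite{CHHL}, driven by vectors with bounded independence. The contribution is its analysis, which reduces a read-twice program to read-twice programs on half as many variables while keeping the accuracy fixed.

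Section 2 describes the model. Section 3 gives the generator and the main results, and explains the induction. Section 4 contains two applications and a comparison with earlier generators, and Section 5 discusses what remains open. All proofs are given in Appendix A.

\section{Computing with read-twice branching programs}

A \textit{branching program} on $x\in\{-1,1\}^n$ is a finite directed acyclic graph with a source and two sinks, labelled $0$ and $1$. Every other node queries a variable $x_i$ and has two outgoing edges, labelled $-1$ and $1$. An input determines a path from the source to a sink, whose label is the output $f(x)$. The \textit{size} is the number of non-sink nodes, and we discard those which cannot be reached from the source. A program is \textit{read-once}, or \textit{read-twice}, if no variable is queried more than once, or more than twice, on any directed path. This is the standard syntactic model of \cite{BRS}. Different paths may read the variables in unrelated orders.

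Two closure properties will be used. Firstly, fixing some variables increases neither the size nor the number of reads. Secondly, the product of two read-once programs is read-twice, since one can be run after the other, and its size is at most the sum of their sizes.

We identify variables with their indices and write $x^U=\prod_{i\in U}x_i$. Every function on $\{-1,1\}^n$ has a multilinear expansion $f(x)=\sum_U\hat f(U)x^U$, which also defines $f(z)$ for $z\in[-1,1]^n$. If $x\sim z$ means that the coordinates of $x\in\{-1,1\}^n$ are independent with means $z_1,\dots,z_n$, then
\begin{equation}
f(z)=\E_{x\sim z}f(x).
\label{extension}
\end{equation}
In particular, $f(0)$ is the mean of $f$ under the uniform distribution. We split the expansion as
\[
f=f^{<d}+f^{\ge d},\qquad f^{<d}(z)=\sum_{|U|<d}\hat f(U)z^U .
\]

A random vector $y\in\{-1,1\}^n$ is \textit{$t$-wise independent} if any set of at most $t$ coordinates is uniformly distributed. A polynomial of degree at most $t$ then has the same mean under $y$ as under the uniform distribution.

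The only external result needed is the hypercontractive inequality \citep[see][Chapter 9]{Bonami,OD}. If $h$ is a multilinear polynomial, $y$ is uniform and $k\ge2$, then
\begin{equation}
\|h(\rho y)\|_k\le\|h(y)\|_2\qquad\text{for }0\le\rho\le(k-1)^{-1/2}.
\label{hyper}
\end{equation}
Consequently, $\|h(y)\|_k\le(k-1)^{j/2}\|h(y)\|_2$ if $h$ is homogeneous of degree $j$.

\section{Computational methods}

Fix $n\ge2$, a size bound $S\ge1$ and an error $0<\varepsilon<1$. Throughout, we use the parameters
\begin{equation}
\begin{gathered}
L=\lceil\log_2(n+1)\rceil,\qquad M=2^LS,\qquad K=\lceil\log_2(M/\varepsilon)\rceil+16,\\
d=KL,\qquad m=16L^3,\qquad t=7Ldm,\\
p=1/\lceil2^{11}L^{3/2}\rceil,\qquad \tau=8K/p^2 .
\end{gathered}
\label{params}
\end{equation}
The generator draws independent vectors $y^{(1)},\dots,y^{(\tau)}$, each of which is $t$-wise independent. Starting from $Z^{(0)}=0$, it sets
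\begin{equation}
Z^{(j)}_i=Z^{(j-1)}_i+\bigl(1-|Z^{(j-1)}_i|\bigr)\,p\,y^{(j)}_i,\qquad j=1,\dots,\tau,
\label{walk}
\end{equation}
and outputs $G=\sgn(Z^{(\tau)})$, taken coordinatewise with $\sgn(0)=1$. Appendix B describes how the $y^{(j)}$ are obtained from the seed.

\begin{thm}\label{main}
The generator $G$ fools every read-twice branching program on $n$ variables of size at most $S$ with error $\varepsilon$. Its seed length is
\[
O\bigl(\log^2(nS/\varepsilon)\,\log^9n\bigr),
\]
and each output bit can be computed from the seed in time polynomial in $\log(nS/\varepsilon)$.
\end{thm}

The seed length is therefore $O(\log^{11}n)$ for polynomial size and inverse polynomial error. It remains polylogarithmic if the size is quasi-polynomial.

\subsection{Low-degree approximation at a noisy point}

\cite{CHHL} showed that the walk \eqref{walk} fools a class closed under restrictions if a single step taken from the origin does. By \eqref{extension}, that step evaluates the program on a noisy copy of $y$. The next Theorem says that the terms of high degree then contribute almost nothing, except on an event of very small probability.

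\begin{thm}\label{step}
Let $y$ be $t$-wise independent and let $f$ be a read-twice branching program of size at most $S$. Then
\[
\Pr\bigl[\,|f^{\ge d}(py)|>2^{-2d}\,\bigr]\le2^{-2dL^3},
\]
and
\[
|\E f(py)-f(0)|\le2^{1-2d}.
\]
\end{thm}

The first inequality is the statement which is proved by induction. It needs two ingredients, a decomposition of $f^{\ge d}$ and a moment bound.

\subsubsection{Splitting the high-degree part}

We group monomials according to the moment at which $d$ of their variables have been read for the last time. This adapts the decomposition of \cite{FK}, which \cite{CLTW} carried over to adaptive read-once programs. We then cut the earlier part of the computation into pieces, as in the lower bounds of \cite{BRS} and \cite{Okol}. Here the cuts depend on the monomial, so that each piece meets only a small part of it.

\begin{lem}\label{split}
Let $f$ be a read-twice program of size $S'\le M$ which queries at most $N$ variables, where $N\ge2$. Then $f^{\ge d}$ is a sum of at most $2^{4d}$ terms of the form
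\begin{equation}
A(x_F)\sum_{T\in\T}x^T\,\E_w\Bigl[w^T\prod_{j=1}^Jr_j(w,x_F)\Bigr].
\label{term}
\end{equation}
In each term, $P$ and $F$ are disjoint sets of variables, $w$ is uniform on $\{-1,1\}^P$, $\T$ is a family of $d$-element subsets of $P$, and $J\le4L+4$. The functions $A$ and $r_j$ take values in $\{0,1\}$, and $r_j$ depends only on the variables in sets $P_j\subseteq P$ and $F_j\subseteq F$. Moreover,
\begin{enumerate}
\item[(a)] $F_1,\dots,F_J$ are disjoint and $|F_j|\le N/2$ for all $j$;
\item[(b)] $|T\cap P_j|\le K$ for all $T\in\T$ and all $j$;
\item[(c)] for every $w$, the function $r_j(w,\cdot)$ has a read-once program on $F_j$ of size at most $S'$.
\end{enumerate}
\end{lem}

The factor $A$ is the remainder of the computation. In a read-once program it would share no variables with the other factors, but here it does. We remove it by squaring, the device used by \cite{BNS} for multiparty protocols and by \cite{Viola} for polynomials. Define
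\[
g_j^{w,w'}(x_F)=r_j(w,x_F)\,r_j(w',x_F).
\]
The square of the term \eqref{term} at a point $z$ turns out to be at most
\begin{equation}
X(z)=\sum_{T,T'\in\T}z^Tz^{T'}\,\E_{w,w'}\Bigl[w^T(w')^{T'}\prod_{j=1}^Jg_j^{w,w'}(z)\Bigr],
\label{X}
\end{equation}
where $w$ and $w'$ are independent.

If $f$ were oblivious, the two copies of $r_j$ could be run in parallel and $g_j^{w,w'}$ would be read-once. In general, $w$ and $w'$ lead the two copies to read $F_j$ in different orders. All that can be said is that $g_j^{w,w'}$ is again read-twice, on at most half as many variables. This is why an induction of depth $L$ is needed.

\subsubsection{Controlling the error in the induction}

A direct use of \eqref{X} would turn an error $\delta$ for the smaller programs into an error of order $n^d\sqrt\delta$ for $f$. Such a loss cannot be repeated $L$ times. Instead, we split each factor $g_j^{w,w'}$ into its low-degree and high-degree parts and expand the product.

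Suppose that the high-degree part is taken for the pieces in a set $B\subseteq\{1,\dots,J\}$, and write $P_B=\bigcup_{j\in B}P_j$. We give up all cancellation among the variables in $P_B$. By property (b), this costs only a factor $(n+1)^{2K}\le2^{2d}$ for each piece in $B$, which is repaid by the bound $2^{-2d}$ on its high-degree part. What is left is a polynomial of low degree. For $C,C'\subseteq P_B$ and $\alpha,\alpha'\in\{-1,1\}^{P_B}$, it is
\begin{equation}
Y(z)=\sum_{\substack{T\in\T\\T\cap P_B=C}}\ \sum_{\substack{T'\in\T\\T'\cap P_B=C'}}z^Tz^{T'}\,
\E\Bigl[w^T(w')^{T'}\prod_{j\notin B}\bigl(g_j^{w,w'}\bigr)^{<d}(z)\Bigm|\alpha,\alpha'\Bigr],
\label{Y}
\end{equation}
where the conditioning fixes $w_{P_B}=\alpha$ and $w'_{P_B}=\alpha'$.

\begin{lem}\label{moment}
If $y$ is $t$-wise independent then, for every choice of $B,C,C',\alpha,\alpha'$,
\[
\Pr\bigl[\,|Y(py)|>2^{-15d}\,\bigr]\le2^{-dm}.
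\]
\end{lem}

It follows that $X(py)$ is usually much smaller than the accuracy assumed for the pieces, and so its square root can be afforded. The square root acts on the threshold and never on the probability of failure. That probability is multiplied by a fixed factor at each level, and $m$ is chosen large enough to pay for all $L$ levels.

\section{Illustrations}

\subsection{Example 1: Comparing two read-once programs}

Let $g$ and $h$ be read-once programs of size at most $S$, each with its own adaptive order. \cite{BCW} showed that equality of $g$ and $h$ can be tested in randomized polynomial time. We consider the distance $\Pr[g(x)\ne h(x)]$.

Any Boolean function of the pair $(g(x),h(x))$ has a read-twice program of size at most $3S$, formed by attaching a copy of $h$ to each sink of $g$. Theorem \ref{main} therefore gives an explicit list of
\[
2^{O(\log^2(nS/\varepsilon)\log^9n)}
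\]
inputs on which the frequency of disagreement is within $\varepsilon$ of the distance. The same list works for all pairs of programs, and only their values on the list are needed.

\subsection{Example 2: Two heads on a random tape}

Consider a machine which runs in polynomial time and logarithmic space, and has two one-way heads on the same tape of random bits. The machine decides from its state which head to advance, so that the heads may drift arbitrarily far apart.

Fix the input. Form a graph whose nodes are the configurations in which a head is about to read a new cell, recording the time, both head positions and the bits last read. Head positions never decrease along a directed path, so each head queries each cell at most once. This is a read-twice program of polynomial size which is, in general, not oblivious. By Theorem \ref{main}, a seed of $O(\log^{11}n)$ bits can replace the random tape. Running through all seeds approximates the acceptance probability deterministically in polylogarithmic space.

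\subsection{Comparison of seed lengths}

Table \ref{compare} places Theorem \ref{main} among the generators discussed in the Introduction. The bounds for read-once programs are shorter, as would be expected, and we have made no attempt to optimize the exponent $11$.

\begin{table}[h!]
\begin{center}
\small
\begin{tabular}{|l|l|l|l|}\hline
Generator & Reads & Order of queries & Seed length\\\hline
\cite{Nisan} & one & fixed, known & $O(\log^2n)$\\
\cite{FK} & one & fixed, unknown & $O(\log^3n)$\\
\cite{CLTW} & one & adaptive & $O(\log^3n)$\\
\cite{GV} & two & fixed, known & $\widetilde O(\sqrt n)$\\
\cite{BPW} & two & fixed, unknown & $(1-\Omega(1))n$\\
\cite{IMZ} & any & adaptive & $S^{1/2+o(1)}$\\
Theorem \ref{main} & two & adaptive & $O(\log^{11}n)$\\\hline
\end{tabular}
\end{center}
\caption{Seed lengths for programs of polynomial size $S$ and constant error.}
\label{compare}
\end{table}

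\section{Conclusions}

Allowing a second, adaptively chosen, read of every bit does not prevent derandomization with a polylogarithmic seed. The proof rests on the fact that read-twice programs reproduce themselves when the last read is removed and the rest is squared. Cutting the computation according to the monomial under study allows this operation to be repeated at every scale with the same accuracy.

The argument does not extend as it stands to non-oblivious programs with $k\ge3$ reads. Squaring then produces $2(k-1)>k$ reads, so that the class is no longer closed. It also uses the bound on reads along all directed paths, and so does not cover the semantic model, in which only paths followed by some input are restricted. We leave both cases open.

\appendix
\section{Proofs}

We record some consequences of \eqref{params}:
\begin{equation}
\begin{gathered}
L\ge2,\qquad n+1\le2^L\le2^K,\qquad 2M+1\le2^K,\\
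4L+4\le6L\le d,\qquad p\sqrt{2m}\le2^{-8}.
\end{gathered}
\label{facts}
\end{equation}
There are at most $(n+1)^j\le2^{jL}$ sets of at most $j$ variables. Hence, if $g$ takes values in $\{0,1\}$ and $z\in[-1,1]^n$, then
\begin{equation}
|g^{<d}(z)|\le2^{(d-1)L},\qquad |g^{\ge d}(z)|\le1+2^{(d-1)L}\le2^{dL}.
\label{crude}
\end{equation}

\begin{proof}[Proof of Lemma \ref{split}]
\textit{Grouping the monomials.} Let $V$ be the set of variables queried by the program. For a node $u$, let $D(u)$ consist of the variables in $V$ which are queried neither at $u$ nor at any node reachable from $u$. Then $D$ is empty at the source, equals $V$ at the sinks and can only grow along an edge.

For an edge $e=(u,v)$, list the elements of $D(v)\setminus D(u)$, putting the variable queried at $u$ first if it is among them. For each $i$ in this list, let $P=P(e,i)$ consist of $D(u)$ and the elements of the list up to and including $i$, and let $F=V\setminus P$. Write $R_e$ for the indicator that the computation uses $e$, and $A_e$ for the function computed from $v$. Since $P\subseteq D(v)$, the function $A_e$ depends only on $x_F$.

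Along any path from the source to a sink, the sets $P(e,i)$ grow to $V$ by one element at a time. For $U\subseteq V$, let $\mathcal E(U)$ be the set of edges $e$ for which some $i\in U$, necessarily unique, has $|U\cap P(e,i)|=d$. This set is empty if $|U|<d$. If $|U|\ge d$, every such path contains exactly one edge of $\mathcal E(U)$, so that $f=\sum_{e\in\mathcal E(U)}A_eR_e$ and
\[
\hat f(U)=\sum_{e\in\mathcal E(U)}\widehat{A_eR_e}(U).
\]
Now $A_eR_e=A_e(x_F)\sum_{T\subseteq P}x^T\E_w[w^TR_e(w,x_F)]$, and the summand $T$ contains exactly the monomials with $U\cap P=T$. Multiplying by $x^U$ and summing over $U$ gives
\begin{equation}
f^{\ge d}(x)=\sum_{(e,i)}A_e(x_F)\sum_{T\subseteq P,\ |T|=d,\ i\in T}x^T\,\E_w\bigl[w^TR_e(w,x_F)\bigr].
\label{first}
\end{equation}

Fix $(e,i)$ with $e=(u,v)$. We claim that
\begin{itemize}
\item[$(*)$] each variable in $F$ is queried at most once on any path from the source to $u$, counting the query at $u$.
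\end{itemize}
Indeed, let $j\in F$. If $j\notin D(v)$, then $j$ is queried at $v$ or beyond. Otherwise, $j$ is in the list but is not first, so $j\notin D(u)$ and $j$ is not the variable of $u$. In both cases $j$ is queried at a node, different from $u$, which is reachable from $u$. The path can be extended to that node, and the read-twice condition gives $(*)$.

\medskip
\textit{Cutting the computation.} If $b$ is reachable from $a$ or equal to it, let $W(a,b)$ be the set of variables queried at nodes other than $b$ on paths from $a$ to $b$. Note that $W(a,a)$ is empty, and that $W(a,c)\subseteq W(a,b)$ if $c$ lies on a path from $a$ to $b$. Given a set $T$ in \eqref{first}, call $(a,b)$ \textit{light} if
\[
|W(a,b)\cap T|\le K\qquad\text{and}\qquad|W(a,b)\cap F|\le N/2 .
\]
Let $\sigma=(e_1,\dots,e_s)$, with $s\ge0$ and $e_j=(u_j,v_j)$, be a sequence of edges which occur in this order on some path from the source to $u$. Let $v_0$ be the source, $u_{s+1}=u$ and $e_{s+1}=e$. Call $\sigma$ \textit{admissible for $T$} if $(v_{j-1},u_j)$ is light for $1\le j\le s+1$ and $(v_{j-1},v_j)$ is not light for $1\le j\le s$.

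Every path from the source to $u$ contains exactly one sequence admissible for $T$. By the monotonicity of $W$, the edge $e_j$ must be the first edge after $v_{j-1}$ whose head $c$ makes $(v_{j-1},c)$ not light, and the sequence must end when there is no such edge. Therefore, for each $T$,
\begin{equation}
R_e=\sum_{\sigma\text{ admissible for }T}R_\sigma ,
\label{skeleton}
\end{equation}
where $R_\sigma$ is the indicator that the computation uses all of $e_1,\dots,e_{s+1}$.

Paths from $v_{j-1}$ to $v_j$, for $j=1,\dots,s$, can be chosen freely and joined into one path, which can then be continued to $u$. So every variable lies in at most two of the sets $W(v_{j-1},v_j)$ and, by $(*)$, every variable of $F$ lies in at most one. At most $2d/K=2L$ of these sets contain more than $K$ elements of $T$, and at most one contains more than $N/2$ elements of $F$. An admissible sequence thus has $s\le2L+1$.

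Substitute \eqref{skeleton} into \eqref{first} and collect the terms with the same $(e,i,\sigma)$. In such a term, $\T$ is the family of those $T$ in \eqref{first} for which $\sigma$ is admissible, and we omit the term if $\T$ is empty. The program has at most $2M$ edges, so by \eqref{facts} the number of terms is at most
\[
2Mn\,(2M+1)^{2L+1}\le2^{K(2L+3)}\le2^{4d}.
\]

The function $R_\sigma$ is a product of $J=2s+2\le4L+4$ indicators, two for each $j=1,\dots,s+1$. The first says that the computation started at $v_{j-1}$ reaches $u_j$. It is computed by the nodes before $u_j$ on paths from $v_{j-1}$ to $u_j$, with $u_j$ replaced by the sink $1$ and all other exits sent to the sink $0$. Its variables are $W(v_{j-1},u_j)$. The second says that the variable of $u_j$ equals the label of $e_j$.

These indicators are the functions $r_1,\dots,r_J$, and we obtain $P_j$ and $F_j$ by intersecting the variables of $r_j$ with $P$ and $F$. The bounds on $|F_j|$ and $|T\cap P_j|$ hold by lightness for indicators of the first kind, and because $1\le\min(K,N/2)$ for those of the second kind. Paths through the pieces can be joined into a path from the source to $u$. Hence $(*)$ shows that the $F_j$ are disjoint and that each $r_j(w,\cdot)$ is read-once.
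\end{proof}

\begin{proof}[Proof of Lemma \ref{moment}]
The polynomial $Y$ has degree at most $(J+2)d\le7Ld$, so $Y^m$ has degree at most $t$. We may therefore compute $\E\,Y(py)^m$ with $y$ uniform. For $x_F\in\{-1,1\}^F$, define
\[
q(y_P,x_F)=p^d\sum_{\substack{T\in\T\\T\cap P_B=C}}y^T\,\E\Bigl[w^T\prod_{j\notin B}r_j(w,x_F)\Bigm|w_{P_B}=\alpha\Bigr],
\]
and define $q'$ in the same way from $C'$ and $\alpha'$.

Fix $x_F$. Up to the factor $p^dy^C\alpha^C$, the function $q$ is a homogeneous polynomial of degree $d-|C|$ in $y_{P\setminus P_B}$. Its coefficients are distinct Fourier coefficients of a $\{0,1\}$-valued function of $w_{P\setminus P_B}$, so their squares sum to at most $1$. By \eqref{hyper} and \eqref{facts}, the $2m$-norm of $q$ over $y_P$ is at most $(p\sqrt{2m})^d\le2^{-8d}$. The same holds for $q'$, and the Cauchy--Schwarz inequality gives
\begin{equation}
\E_{y_P}(qq')^m\le2^{-16dm}\qquad\text{for every }x_F.
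\label{qq}
\end{equation}

Now fix $y_P$. As a function of $x_F$, the product $qq'$ is the right-hand side of \eqref{Y} with $z_P=py_P$ and with $g_j^{w,w'}(x_F)$ in place of $(g_j^{w,w'})^{<d}(z)$. Let $\Pi$ be the orthogonal projection which deletes every monomial in $x_F$ having at least $d$ variables in some $F_j$ with $j\notin B$. Since the $F_j$ are disjoint,
\[
\Pi\prod_{j\notin B}g_j^{w,w'}=\prod_{j\notin B}\bigl(g_j^{w,w'}\bigr)^{<d}.
\]
Thus $Y(py)$ is the multilinear polynomial $\Pi(qq')$ evaluated at $py_F$. As $p\le m^{-1/2}$ and $m$ is even, \eqref{hyper} gives
\[
\E_{y_F}Y(py)^m\le\|\Pi(qq')\|_2^m\le\|qq'\|_2^m\le\E_{x_F}(qq')^m ,
\]
where the norms are over uniform $x_F$. Averaging over $y_P$ and using \eqref{qq}, we find that $\E\,Y(py)^m\le2^{-16dm}$. The result follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
Put $z=py$. For $0\le\ell\le L$, let $\mathcal C_\ell$ be the class of read-twice programs which query at most $2^\ell$ variables and have size at most $2^{L-\ell}S$. Let
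\[
\gamma_\ell=\max_{f\in\mathcal C_\ell}\Pr\bigl[\,|f^{\ge d}(z)|>2^{-2d}\,\bigr].
\]
Then $\gamma_0=0$, and $\mathcal C_L$ contains all the programs in the statement.

Let $\ell\ge1$ and $f\in\mathcal C_\ell$. Apply Lemma \ref{split} with $N=2^\ell$ and consider one term \eqref{term}. By (a) and (c), every $g_j^{w,w'}$ belongs to $\mathcal C_{\ell-1}$. These functions do not depend on $y$. Since $P$ and $F$ are disjoint, the value of the term at $z$ is $\E_{x_F\sim z}[A(x_F)Q(x_F)]$, where
\[
Q(x_F)=\sum_{T\in\T}z^T\,\E_w\Bigl[w^T\prod_{j=1}^Jr_j(w,x_F)\Bigr].
\]
Its square is at most $\E_{x_F\sim z}Q(x_F)^2$. The sets $F_j$ are disjoint, so $\E_{x_F\sim z}\prod_jg_j^{w,w'}(x_F)=\prod_jg_j^{w,w'}(z)$. Hence $\E_{x_F\sim z}Q(x_F)^2=X(z)$, with $X$ as in \eqref{X}.

Write each $g_j^{w,w'}$ as the sum of its two parts and expand the product in \eqref{X}. For $j\in B$, the function $g_j^{w,w'}$ depends on $w$ and $w'$ only through $\alpha=w_{P_B}$ and $\alpha'=w'_{P_B}$, and we denote it by $g_j^{\alpha,\alpha'}$. Then
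\begin{equation}
X(z)=\sum_B\sum_{C,C'}\E_{\alpha,\alpha'}[I],\qquad
I=Y(z)\prod_{j\in B}\bigl(g_j^{\alpha,\alpha'}\bigr)^{\ge d}(z),
\label{expand}
\end{equation}
where $Y$ is given by \eqref{Y}, and $C,C'$ range over the distinct sets $T\cap P_B$ with $T\in\T$. By (b), these sets have at most $K|B|$ elements, so there are at most $2^{d|B|}$ of them. There are also at most $|\T|\le2^{dL}$ of them.

Fix $B,C,C',\alpha,\alpha'$. By Lemma \ref{moment} and the definition of $\gamma_{\ell-1}$, the bound
\begin{equation}
|I|\le2^{-15d}\,2^{-2d|B|}
\label{good}
\end{equation}
fails with probability at most $J\gamma_{\ell-1}+2^{-dm}$. By \eqref{crude}, we always have $|I|\le2^{dL(J+2)}$.

Let $\xi$ be the sum in \eqref{expand} with $I$ replaced by $|I|$ when \eqref{good} fails and by zero otherwise. Using $J\le d$ and $J+4\le8L$, we obtain
\begin{align*}
X(z)&\le\sum_B2^{2d|B|}\,2^{-15d}\,2^{-2d|B|}+\xi\ \le\ 2^{-14d}+\xi,\\
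\E\,\xi&\le2^J\,2^{2dL}\,2^{dL(J+2)}\bigl(J\gamma_{\ell-1}+2^{-dm}\bigr)
\ \le\ 2^{2d+8dL^2}\bigl(\gamma_{\ell-1}+2^{-dm}\bigr).
\end{align*}
If $X(z)>2^{-12d}$ then $\xi>2^{-13d}$. By Markov's inequality, this has probability at most $2^{15d+8dL^2}(\gamma_{\ell-1}+2^{-dm})$.

If $X(z)\le2^{-12d}$ for all the terms, of which there are at most $2^{4d}$, then $|f^{\ge d}(z)|\le2^{4d}\,2^{-6d}=2^{-2d}$. A union bound, together with $L^2\ge4$, now gives
\[
\gamma_\ell\le2^{19d+8dL^2}\bigl(\gamma_{\ell-1}+2^{-dm}\bigr)\le2^{13dL^2}\bigl(\gamma_{\ell-1}+2^{-dm}\bigr).
\]
Thus $\gamma_\ell+2^{-dm}\le2^{14dL^2}(\gamma_{\ell-1}+2^{-dm})$, and so
\[
\gamma_L\le2^{14dL^3-dm}=2^{-2dL^3}.
\]
This is the first inequality. Since $t\ge d$, we have $\E f^{<d}(z)=f(0)$. Hence, by \eqref{crude},
\[
|\E f(z)-f(0)|\le\E|f^{\ge d}(z)|\le2^{-2d}+2^{dL}\gamma_L\le2^{1-2d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
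The argument is that of \cite{CHHL}, and is included for completeness. The walk \eqref{walk} stays in $[-1,1]^n$. Condition on $Z^{(j-1)}=c$. Let $f'$ be the random restriction of $f$ which, independently for each $i$, fixes $x_i=\sgn(c_i)$ with probability $|c_i|$. By \eqref{extension},
\[
f(Z^{(j)})=\E_{f'}f'(py^{(j)})\qquad\text{and}\qquad f(c)=\E_{f'}f'(0).
\]
Each $f'$ is read-twice of size at most $S$. Applying Theorem \ref{step} at each step gives
\[
|\E f(Z^{(\tau)})-f(0)|\le\tau\,2^{1-2d}.
\]

Under the same conditioning,
\[
1-|Z^{(j)}_i|\le1-\sgn(c_i)Z^{(j)}_i=(1-|c_i|)\bigl(1-p\,\sgn(c_i)\,y_i^{(j)}\bigr).
\]
The sign $y_i^{(j)}$ is uniform and $\frac12(\sqrt{1+p}+\sqrt{1-p})\le1-p^2/8$. Therefore,
\[
\E\bigl(1-|Z^{(\tau)}_i|\bigr)\le\E\sqrt{1-|Z^{(\tau)}_i|}\le e^{-\tau p^2/8}=e^{-K}.
\]
A draw $x\sim Z^{(\tau)}$ differs from $G$ with probability at most $\sum_i(1-|Z^{(\tau)}_i|)$. By \eqref{extension}, $\E|f(Z^{(\tau)})-f(G)|\le ne^{-K}$.

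Finally, $\tau\le2^{27}KL^3\le2^{27}K^4\le2^{27+K}$, because $K\ge16$, and $2d\ge4K$. The total error is thus at most
\[
2^{28-3K}+n2^{-K}\le(n+1)2^{-K}\le M2^{-K}\le\varepsilon .
\]
The seed length and running time are established in Appendix B.
\end{proof}

\section{Additional details of computational methods}

\subsubsection*{Drawing $y^{(j)}$}

Identify the indices $1,\dots,n$ with distinct elements of the field with $2^L$ elements. An irreducible polynomial which defines this field can be found deterministically in time polynomial in $L$ \citep{Shoup}. Use $tL$ bits of the seed as the coefficients of a polynomial of degree less than $t$, and let $y^{(j)}_i$ be $1$ or $-1$ according to the first bit of its value at $i$. By interpolation, the values at any $t$ or fewer distinct points are independent and uniform. Separate bits are used for each $j$, so the seed length is
\[
\tau tL=O(KL^3\cdot KL^5\cdot L)=O(K^2L^9),
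\]
where $K=O(\log(nS/\varepsilon))$ and $L=O(\log n)$.

\subsubsection*{Updating $Z^{(j)}$}

Each coordinate of \eqref{walk} is updated separately. Since $1/p$ is an integer, $Z_i^{(j)}$ is an integer multiple of $p^j$ and can be stored exactly in $O(\tau\log L)$ bits. One output bit needs $\tau$ polynomial evaluations and $\tau$ such updates, which takes time polynomial in $K$.

\begin{thebibliography}{99}
\small

\bibitem[Ajtai and Wigderson(1985)]{AW}
Ajtai, M. and Wigderson, A. (1985). Deterministic simulation of probabilistic constant depth circuits. In \textit{Proceedings of FOCS}.

\bibitem[Babai et al.(1992)]{BNS}
Babai, L., Nisan, N. and Szegedy, M. (1992). Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. \textit{Journal of Computer and System Sciences}, 45.

\bibitem[Blum et al.(1980)]{BCW}
Blum, M., Chandra, A. K. and Wegman, M. N. (1980). Equivalence of free Boolean graphs can be decided probabilistically in polynomial time. \textit{Information Processing Letters}, 10.

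\bibitem[Bogdanov et al.(2012)]{BPW}
Bogdanov, A., Papakonstantinou, P. and Wan, A. (2012). Pseudorandomness for linear length branching programs and stack machines. In \textit{Proceedings of RANDOM}.

\bibitem[Bonami(1970)]{Bonami}
Bonami, A. (1970). \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. \textit{Annales de l'Institut Fourier}, 20.

\bibitem[Borodin et al.(1993)]{BRS}
Borodin, A., Razborov, A. and Smolensky, R. (1993). On lower bounds for read-$k$-times branching programs. \textit{Computational Complexity}, 3.

\bibitem[Chattopadhyay et al.(2019)]{CHHL}
Chattopadhyay, E., Hatami, P., Hosseini, K. and Lovett, S. (2019). Pseudorandom generators from polarizing random walks. \textit{Theory of Computing}, 15.

\bibitem[Chen et al.(2023)]{CLTW}
Chen, L., Lyu, X., Tal, A. and Wu, H. (2023). New PRGs for unbounded-width/adaptive-order read-once branching programs. In \textit{Proceedings of ICALP}, 39:1--39:20.

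\bibitem[Cheng et al.(2026)]{CHW}
Cheng, K., Huang, S. and Wu, R. (2026). Simulating space bounded read-$k$ PTMs with space bounded read-once PTMs. arXiv:2611.17690.

\bibitem[Forbes and Kelley(2018)]{FK}
Forbes, M. A. and Kelley, Z. (2018). Pseudorandom generators for read-once branching programs, in any order. In \textit{Proceedings of FOCS}. arXiv:1808.06265.

\bibitem[Gurjar and Volk(2020)]{GV}
Gurjar, R. and Volk, B. L. (2020). Pseudorandom bits for oblivious branching programs. \textit{ACM Transactions on Computation Theory}, 12. arXiv:1708.02054.

\bibitem[Haramaty et al.(2018)]{HLV}
Haramaty, E., Lee, C. H. and Viola, E. (2018). Bounded independence plus noise fools products. \textit{SIAM Journal on Computing}, 47.

\bibitem[Impagliazzo et al.(2012)]{IMZ}
Impagliazzo, R., Meka, R. and Zuckerman, D. (2012). Pseudorandomness from shrinkage. In \textit{Proceedings of FOCS}.

\bibitem[Impagliazzo et al.(1994)]{INW}
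Impagliazzo, R., Nisan, N. and Wigderson, A. (1994). Pseudorandomness for network algorithms. In \textit{Proceedings of STOC}.

\bibitem[Nisan(1992)]{Nisan}
Nisan, N. (1992). Pseudorandom generators for space-bounded computation. \textit{Combinatorica}, 12.

\bibitem[O'Donnell(2014)]{OD}
O'Donnell, R. (2014). \textit{Analysis of Boolean Functions}. Cambridge University Press.

\bibitem[Okolnishnikova(1993)]{Okol}
Okolnishnikova, E. A. (1993). On lower bounds for branching programs. \textit{Siberian Advances in Mathematics}, 3.

\bibitem[Shoup(1990)]{Shoup}
Shoup, V. (1990). New algorithms for finding irreducible polynomials over finite fields. \textit{Mathematics of Computation}, 54.

\bibitem[Viola(2009)]{Viola}
Viola, E. (2009). The sum of $d$ small-bias generators fools polynomials of degree $d$. \textit{Computational Complexity}, 18.

\end{thebibliography}

\end{document}
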